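# Irreducibility and Galois Groups of Truncated $E$-Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be any $E$-function with rational coefficients that is not a polynomial. We prove that every sufficiently long truncation of $f$ is irreducible, apart from a factor of bounded degree whose roots are algebraic zeros of $f$ itself. The Galois group of the irreducible part acts as the alternating or symmetric group on a system of blocks of bounded size.

*2020 Mathematics Subject Classification:* Primary 11R09; Secondary 11R32, 11J91, 30C15.

*Key words and phrases:* $E$-functions, truncated power series, irreducibility, Galois groups, Szegő curve.

## 1. Introduction and outline

Consider a series with rational coefficients and its truncations,
$$
f(x)=\sum_{j\ge0}a_jx^j=\sum_{j\ge0}b_j\frac{x^j}{j!},\qquad f_n(x)=\sum_{j=0}^n a_jx^j .
$$
We call $f$ an *$E$-function* if it satisfies a nonzero linear differential equation over $\mathbb Q(x)$, and if both $|b_j|$ and the common denominator of $b_0,\dots,b_j$ are at most $C^{j+1}$. Throughout, $f$ is an $E$-function that is not a polynomial. By the Siegel–Shidlovskii theorem [18], it has finitely many algebraic zeros. Let $Q_f$ be the monic polynomial with these zeros, counted with multiplicity.

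For $f=e^x$, Schur [15, 16] proved that every $f_n$ is irreducible, with Galois group containing $A_n$, and Coleman [5] explained this by Newton polygons. Many related families have since been treated; see Shorey and Tijdeman [19], Bary-Soroker and Ben-Porath [2], and the survey [14]. Katz and Rivin [11] asked what happens for a general series, and found Schur's behavior in many experiments. Weinbaum [22] proved that, for each shifted exponential $\sum x^j/(a+j)!$ with $a$ a positive integer, the group is $S_n$ for a density-one set of $n$. Outside the class of $E$-functions, Seki [17] proved irreducibility for the Catalan series.

These results depend on explicit knowledge of the primes dividing the coefficients. We show that irreducibility needs no such knowledge.

**Theorem 1.1.** *For all sufficiently large $n$ we have $f_n=Q_nP_n$ in $\mathbb Q[x]$, where $Q_n$ is a monic divisor of $Q_f$ and $P_n$ is irreducible. Moreover, for each fixed $D$ and all sufficiently large $n$, the polynomial $P_n$ is irreducible over every number field of degree at most $D$.*

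**Theorem 1.2.** *There is an integer $B_f$ such that, for all sufficiently large $n$, the group $G_n=\operatorname{Gal}(P_n/\mathbb Q)$ has a system of blocks of size at most $B_f$ on which it acts as the alternating or symmetric group.*

Neither $Q_n$ nor the blocks can be omitted: the odd truncations of $(1-x)\cos x$ are $1-x$ times a polynomial in $x^2$.

**Corollary 1.3.**

1. *If $f$ has no algebraic zero, then $f_n$ is irreducible for all large $n$. If also every $a_j$ is nonzero, then $A_n\le \operatorname{Gal}(f_n/\mathbb Q)$ for all large $n$ coprime to $B_f!$.*
2. *All sufficiently long truncations of a hypergeometric series ${}_pF_q$ with $p\le q$ and parameters in $\mathbb Q\setminus\mathbb Z_{\le0}$ are irreducible.*

For example, part 1 applies to the sum of Bessel functions $J_0+J_1$. Here $a_{2j}$ is a square up to sign and $a_{2j+1}^2=|a_{2j}a_{2j+2}|$. For even $n$, every edge of every Newton polygon of $f_n$ therefore has even length and height, so the polygons cannot exclude a factor of degree $n/2$.

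Our thresholds for $n$ are not effective. We do not determine the block size in general, and we do not decide between the alternating and symmetric groups.

The paper is organized as follows. Section 2 shows that hypothetical factors of $f_n$ converge to a set $Z$ of zeros of $f$. Section 3 proves that about $\varepsilon n$ power sums of the factor agree exactly with those of $Z$. Section 4 turns this into a spectral gap for the $0$–$1$ sequence that records which roots along the Szegő curve belong to the factor. A theorem of Szegő makes that sequence periodic, and a corner of the curve makes it constant. This proves Theorem 1.1. Section 5 deduces Theorem 1.2, using the classification of finite simple groups through a theorem of Maróti.

Dividing $f$ by its lowest term, we assume from now on that $f(0)=1$. Constants may depend on $f$ and $D$, zeros are counted with multiplicity, and subsequences are not relabeled.

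## 2. Arithmetic of the Factors

For a multiset $Z\subset\mathbb C^\times$, let $n_Z(R)$ count its elements of modulus at most $R$. When $n_Z(R)\le CR$ for all $R>0$, put
$$
\ell_Z(x)=\sum_{\alpha\in Z}\frac{x^2}{\alpha(x-\alpha)}=-\sum_{k\ge2}\Big(\sum_{\alpha\in Z}\alpha^{-k}\Big)x^k .
$$
Then
$$
|\ell_Z(x)|\ll R^2\Big(1+\sum_{\alpha\in Z,\ |\alpha|\le2R}\frac1{|x-\alpha|}\Big)\qquad(|x|\le R,\ R\ge1).\tag{2.1}
$$
Since $|f(x)|,|f_n(x)|\le e^{C|x|}$, Jensen's formula shows that the zeros of $f$ and $f_n$ satisfy the counting condition uniformly. If $g$ is $f$, or a factor of $f_n$ with $g(0)=1$, we write $\ell_g=x\,(g'/g-g'(0))$ for the function attached to its zeros.

**Definition 2.1.** A series $\sum F_jx^j/j!$ with algebraic coefficients is *admissible* with constant $C$ if all conjugates of $F_j$ have modulus at most $C^{j+1}$, and $F_0,\dots,F_j$ have a common denominator at most $C^{j+1}$.

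Sums and products of admissible series are admissible. Taking a norm gives *Liouville's inequality*: if an admissible series over a field of degree at most $D$ begins with $cx^K$, where $c\neq0$ and $K\ge1$, then $|c|\ge(C'K)^{-K}$ with $C'=C'(C,D)$.

The goal of this section is the following.

**Theorem 2.2.** *Let $f_n=g\tilde g$ over a number field of degree at most $D$, with $g(0)=\tilde g(0)=1$. Then $f_n\ell_g$ is admissible, with a constant depending only on $f$ and $D$.*

### 2.1. The Denominators of $f$

We use the theorems of André, Chudnovsky and Katz [1, §3]. The minimal operator $\mathcal L$ of the $G$-function $\sum b_jt^j$ is a $G$-operator. Such operators are Fuchsian with rational exponents and are closed under products, and their solutions in $\mathbb Q[[t]]$ are $G$-functions. In particular, there is a recurrence
$$
\sum_{i=0}^sq_i(m)b_{m-i}=0,\qquad q_i\in\mathbb Z[m],\quad \deg q_i\le d,\tag{2.2}
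$$
in which $q_0$ and $q_s$ have degree $d$ and only rational roots. It follows that $\deg f_n=n-O(1)$.

**Lemma 2.3.** *We have $v_p(a_j)\ge-Cj/p$ for all primes $p$ and all $j$. Moreover, for every $K\ge2$ there is a positive integer $\Delta\le C^K$ such that, for all $p$ and $j$,*
$$
\log|b_j|_p\le(1+j/K)\,\epsilon_p,\qquad \epsilon_p:=\log|\Delta|_p^{-1}+C\log(pK).
$$

*Proof.* Any finite set of primes can be absorbed into $C$ and $\Delta$. Fix $m_0\ge s$ beyond the roots of $q_0q_s$. We may assume that $p$ divides neither the leading coefficient of $q_0$ nor the denominators of $b_0,\dots,b_{m_0}$. For $m_0\le j_0<j$, factoring $q_0$ into linear forms gives
$$
v_p\Big(\prod_{j_0<m\le j}q_0(m)\Big)\le d\sum_{k\ge1,\ p^k\le Cj}\Big(\frac{j-j_0}{p^k}+1\Big).\tag{2.3}
$$
This is $O(j/p)$, as is $v_p(j!)$, and the first assertion follows.

Write (2.2) as $q_0(m)\mathbf b_m=N(m)\mathbf b_{m-1}$, where $\mathbf b_m=(b_m,\dots,b_{m-s+1})^T$. Let $W_m$ be the matrix solution with $W_{m_0}=I$. The generating series of its entries are killed by operators $(d/dt)^k\mathcal L$, up to a shift of index, so they are $G$-functions. Also, $1/\det W_m$ is a geometric sequence times a product of $d$ quotients of Pochhammer symbols with rational parameters. It therefore has common denominators of exponential size [18, Ch. 5].

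Hence some $\Delta\le C^K$ clears the denominators of $\mathbf b_m$ and $W_{m+K}W_m^{-1}$ for $m_0\le m\le m_0+dK$. For these $m$, the entries of
$$
N(m+K)\cdots N(m+1)=q_0(m+1)\cdots q_0(m+K)\,W_{m+K}W_m^{-1}
$$
have valuation at least $d\,v_p(K!)-v_p(\Delta)$. They are polynomials in $m$ of degree at most $dK$, so Newton interpolation extends this bound to every integer $m$.

Now write $j=j_0+kK$ with $m_0\le j_0<m_0+K$. Using (2.3) and $v_p(K!)\ge K/(p-1)-\log_p(pK)$, we obtain
$$
\log|b_j|_p\le(k+1)\log|\Delta|_p^{-1}+dk\log(pK)+d\log(Cj).
$$
Since $\log j\le\log K+j/K$, this proves the lemma. ∎

*Proof of Theorem 2.2.* Let $\alpha$ be a root of $f_n$. For $|x|=R\ge1$ we have $|f_n(x)/(x-\alpha)|\le2e^{3CR}/|\alpha|$; when $|\alpha|\le2R$, use the maximum principle on $|x|\le3R$. As $\sum|\alpha|^{-2}\ll1$, it follows that $|f_n\ell_g|\ll R^2e^{3CR}$. The same holds for each conjugate of $g$, so Cauchy's inequality gives the required bound on conjugates.

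For the denominators, write $xg'\tilde g=\sum c_jx^j$. Every $p$-adic Gauss norm is multiplicative, so $\|xg'\tilde g\|_r\le\|f_n\|_r$. Let $j\le K$.

If $p>CDK$, take $r=p^{-C/p}$. Lemma 2.3 gives $|c_j|_p<p^{1/D}$, so $c_j$ is integral above $p$.

If $p\le CDK$, take $r=p^{-1/(p-1)}e^{-\epsilon_p/K}$. Then $\|f_n\|_r\le e^{\epsilon_p}$, and hence $|j!\,c_j|_p\le pKe^{2\epsilon_p}$.

By Chebyshev's bound, the numbers $j!\,c_j$ with $j\le K$ have a common denominator $e^{O(K)}$. Finally, $f_n\ell_g=xg'\tilde g-c_1xf_n$. ∎

### 2.2. Passing to the Limit

For Sections 3 and 4, fix factorizations $f_n=g_n\tilde g_n$ as in Theorem 2.2, for infinitely many $n$, over fields $L_n\subset\mathbb C$ of degree at most $D$.

Each coefficient of $f_n\ell_{g_n}$ has bounded height and degree. After passing to a subsequence, each is eventually constant. By Hurwitz's theorem we may also assume that the zeros of $g_n$ converge to a submultiset $Z$ of the zeros of $f$. Then $\ell_{g_n}\to\ell_Z$ coefficientwise. Thus $f\ell_Z$ is admissible, and its coefficients generate a field $L$ contained in $L_n$ for large $n$. Put
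$$
v_n=\ell_{g_n}-\ell_Z .
$$
The series $ff_nv_n$ are uniformly admissible, and $\operatorname{ord}_0v_n\to\infty$.

The same statements hold for $\tilde g_n$ and the complement of $Z$, and the corresponding difference $\tilde v_n$ satisfies
$$
v_n+\tilde v_n=\ell_{f_n}-\ell_f.\tag{2.4}
$$
If $v_n=0$, then $Z$ is the zero set of $g_n$, and so $g_n\mid Q_f$. We will show that $v_n$ or $\tilde v_n$ vanishes along a subsequence.

## 3. Rigidity of the Limit

**Theorem 3.1.** *In the setting of Subsection 2.2:*

1. *There is $\varepsilon>0$ such that $\operatorname{ord}_0v_n\ge\varepsilon n$ for all large $n$.*
2. *If $\liminf_{R\to\infty}n_Z(R)/R=0$, then $Z$ is finite.*

The proof has three steps.

1. A subharmonic function cannot have a certain kind of maximum at the tip of a slit.
2. The zeros of $f$ lie along rays, in clusters whose moments have only finitely many relevant exponential sizes.
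3. Together, these facts make the first nonzero coefficient too small for Liouville's inequality.

### 3.1. Subharmonic Limits

We use the following compactness theorem [10, Theorem 4.1.9]. Consider subharmonic functions $\psi_j$ on a domain, locally uniformly bounded above. Either they tend to $-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $\psi$. In the second case the Riesz measures converge, and $\limsup\psi_j(z_j)\le\psi(z)$ whenever $z_j\to z$. We call this last fact *Hartogs' lemma*. For the upper bound it suffices that the positive parts be bounded in $L^1_{\rm loc}$.

**Lemma 3.2.** *Let $\chi\le0$ near $z_0$, with $\chi(z_0)=0$, and suppose that $\chi+U$ is subharmonic for some Lipschitz function $U$. If $\chi$ is subharmonic on an open circular sector with vertex $z_0$ and opening greater than $\pi$, then $\chi=0$ on that sector.*

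*Proof.* Take $z_0=0$, and let the positive axis bisect the sector. If the conclusion fails, then $\chi<0$ on the sector. Choose a smaller sector $|z|\le r_1$, $|\arg z|\le\pi/(2\tau)$, with $\tau<1$. On it, the maximum principle gives $\chi\le-c\operatorname{Re}z^\tau$ for some $c>0$.

The mean of $\chi$ on $|z|=r$ is therefore at most $-c'r^\tau$. The sub-mean inequality for $\chi+U$ shows that it is at least $-Cr$. These bounds conflict as $r\to0$. ∎

### 3.2. The Zeros of $f$

By André's theory and Borel summation (see [7, §4]), every direction lies in an open sector where, for large $|x|$, we have a finite sum
$$
f(x)=\sum_\lambda\phi_\lambda(x)e^{\lambda x}.
$$
Each $\phi_\lambda$ is the $1$-sum of an expansion in rational powers of $1/x$ and powers of $\log x$. Such sums form a differential ring and are determined by their expansions. Hence every nonzero element of their fraction field $\mathbb K$ is asymptotic to $cx^a(\log x)^b$, with $c\ne0$ and $a,b$ real.

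Let $H=\sum\phi_\lambda e^{\lambda x}$ be any nonzero finite sum over $\mathbb K$, and let $\|H\|(x)$ be the modulus of its largest term. As $x\to\infty$ in a closed subsector, the functions $z\mapsto H(x+z)/\|H\|(x)$ form a normal family whose limits are nonzero exponential sums. Thus $H$ has boundedly many zeros in each unit disc, and
$$
|H(x)|\asymp\|H\|(x)\quad\text{at distance at least $1$ from its zeros.}\tag{3.1}
$$
Also, $R^{-1}\log|H(Rz)|\to\max_\lambda\operatorname{Re}\lambda z$ in $L^1_{\rm loc}$.

For $H=f$, these limits define a Lipschitz, positively homogeneous, subharmonic function $h$ on $\mathbb C$. Its maximum on the unit circle is the exponential type $\Lambda=\limsup|b_j|^{1/j}$ of $f$, which is positive because of the denominator condition.

Call a ray *critical* if at least two exponents $\lambda$ attain the maximum on it. There are finitely many such rays. They cut $\mathbb C^\times$ into *regular sectors* $S$, on which $h(z)=\operatorname{Re}\lambda_Sz$; if there are none, $S=\mathbb C^\times$. On a compact subset of $S$ the convergence is uniform, and $f(Rz)\ne0$ for large $R$.

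Zeros near a critical ray may be exponentially close to one another. The next lemma controls this. Fix such a ray, rotate it to the positive axis, and write $D_\mu(\eta)=\{|x-\mu|\le e^{-\eta|\mu|}\}$.

**Lemma 3.3.** *There are $\eta_0>0$ and a set $\mathcal M$ with the following properties. Call the zeros of $f$ in $D_\mu(\eta_0)$ the cluster at $\mu\in\mathcal M$.*

1. *We have $\operatorname{Im}\mu=O(\log|\mu|)$, and each vertical strip of width $1$ contains $O(1)$ points of $\mathcal M$. The clusters are disjoint and of bounded size. They contain all but $o(R)$ of the zeros of modulus at most $R$ in a thin sector around the ray.*
2. *Fix $0<\eta\le\eta_0$. For large $\mu$, the only zeros in $D_\mu(\eta)$ are those of the cluster, and $|f|\ge e^{h(\mu)-C\eta|\mu|}$ on the boundary. For every $M$ there is $M'$ such that a holomorphic perturbation of size at most $e^{h(\mu)-M'|\mu|}$ on this disc preserves the number of zeros and moves each by at most $e^{-M|\mu|}$.*
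3. *For every $M$ there is a finite set $\Gamma$ such that each moment*
$$
\sum_{\alpha\ \text{in the cluster}}w_\alpha(\alpha-\mu)^l\qquad(w_\alpha\in\{0,\pm1\},\ l\ge0)
$$
*has modulus either at most $e^{-M|\mu|}$ or equal to $e^{-(\gamma+o(1))|\mu|}$ with $\gamma\in\Gamma$.*

To prepare the proof, let $\lambda_0$ attain the maximum on the ray and put $F=e^{-\lambda_0x}f$. Its exponents have nonpositive real part. Let $F_0$ be the sum of its terms with purely imaginary exponent, and let $\Omega$ be the group generated by all its exponents. Define
$$
\mathcal R=\mathbb K[\Omega],\qquad\mathcal R_0=\mathbb K[\Omega\cap i\mathbb R].
$$
The ring $\mathcal R_0$ is a Laurent polynomial ring in $r\ge1$ variables.

At a zero of a nonzero $H\in\mathcal R_0$, two terms have comparable size. So $\operatorname{Im}x$ is within $O(1)$ of one of finitely many functions $a\log|x|+b\log\log|x|$. In particular, there are $O(1)$ zeros in each vertical strip of width $1$. If the exponents of $H$ span an interval of length $\tau$, convergence of Riesz measures shows that it has $\tau R/2\pi+o(R)$ zeros of modulus at most $R$. For the same reason, $F$ and $F_0$ have equally many zeros in a thin sector, up to $o(R)$.

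**Proposition 3.4.** *Let $\Theta\in\mathcal R_0$ be irreducible and let $H\in\mathcal R$. Either $H$ vanishes at all large zeros $\mu$ of $\Theta$, or $|\mu|^{-1}\log|H(\mu)|$ has a finite limit along a density-one subset of them.*

*Proof.* Write $H=\sum e^{\nu x}H_\nu$, with $H_\nu\in\mathcal R_0$ and distinct $\operatorname{Re}\nu$, and discard the terms divisible by $\Theta$. All elements of $\mathcal R_0$ are at most $|\mu|^{O(1)}$ at the zeros of $\Theta$. So it suffices to prove the following: if $H\in\mathcal R_0$, $\Theta\nmid H$ and $\eta>0$, then the zeros with $|H(\mu)|\le e^{-\eta|\mu|}$ have density zero.

If $r=1$, the ideal $(\Theta,H)$ contains $1$, and this is clear. Otherwise $\mathcal R_0/(\Theta,H)$ has dimension at most $r-2$. The monomials with multidegree in $[-N,N]^r$ therefore span a space of dimension $O(N^{r-2})$ in it.

Fix $0<\tau<1$. The exponents of these monomials lie in an interval of length $O(N)$, so $\gg\tau N^{r-1}$ of them lie in one interval of length $\tau$. For large $N$ we obtain a nonzero $H_1\in(\Theta,H)$ whose exponents lie in that interval.

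At each zero in question, $H_1(\mu)$ is exponentially small, whereas $\|H_1\|(\mu)\ge|\mu|^{-O(1)}$. By (3.1), $\mu$ is within distance $1$ of a zero of $H_1$. These zeros therefore have upper density $O_\Theta(\tau)$, and $\tau$ is arbitrary. ∎

*Proof of Lemma 3.3.* Let $\Theta$ be an irreducible factor of $F_0$. By diagonalization, choose a density-one set of its zeros along which Proposition 3.4 holds for every element of the countable ring generated over $\mathbb Q$ by $F$, $F_0$ and their derivatives. Let $\mathcal M$ be the union of these sets over the finitely many $\Theta$, with finitely many points removed.

Let $k$ be least with $\Theta\nmid F_0^{(k)}$. It exists because the zeros of $F_0$ have bounded multiplicity. Along the chosen zeros, for some $c>0$,
$$
|F^{(k)}(\mu)|=e^{o(|\mu|)},\qquad|F^{(j)}(\mu)|\le e^{-c|\mu|}\quad(j<k).
$$
Moreover, $|F|\le|\mu|^{O(1)}$ on the unit disc about $\mu$. Choose $\eta_0$ with $2k\eta_0<c$ for every $\Theta$. Then
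$$
F(\mu+z)\sim F^{(k)}(\mu)\frac{z^k}{k!}\qquad\big(e^{-2\eta_0|\mu|}\le|z|\le e^{-\eta|\mu|}\big).
$$
Hence $F$ has exactly $k$ zeros $\alpha_i$ in $D_\mu(\eta)$, all lying in $D_\mu(2\eta_0)$, and
$$
|F(x)|=e^{o(|\mu|)}\prod_i|x-\alpha_i|\qquad(x\in D_\mu(\eta)).
$$
This gives the lower bound in part 2. The perturbation statement follows from Rouché's theorem, applied to the components of the union of the discs of radius $e^{-(M+1)|\mu|}$ about the $\alpha_i$.

The same expansion shows that $\mu$ is the only zero of $F_0$ in $D_\mu(\eta_0/2)$, and that it has multiplicity $k$. So the clusters are disjoint, and comparing the zero counts of $F$ and $F_0$ gives part 1.

For part 3, only $l\le(M+1)/\eta_0$ needs attention. Put
$$
T_\mu(z)=z^{J+1}+\sum_{j\le J}F^{(j)}(\mu)\frac{z^j}{j!},
$$
with roots $y_1,\dots,y_{J+1}$. If $J$ is large, part 2 shows that $k$ of these roots are within $e^{-(M+1)|\mu|}$ of the numbers $\alpha_i-\mu$. Extend the weights by zeros. The moment is then within $O(e^{-(M+1)|\mu|})$ of a root of
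$$
\prod_{\pi\in S_{J+1}}\Big(t-\sum_iw_iy_{\pi(i)}^{\,l}\Big).
$$
The coefficients of this monic polynomial are values at $\mu$ of fixed elements of $\mathbb Q[F,F',\dots]$. Each is zero or has a fixed exponential rate. The moduli of the roots are given, up to bounded factors, by the Newton polygon of the moduli of the coefficients. So each root is zero or has one of finitely many exponential rates. There are finitely many choices of $\Theta$, $w$ and $l$, which proves part 3. ∎

### 3.3. The First Nonzero Coefficient

**Proposition 3.5.** *There is no sequence of functions $\rho=c_Kx^K+O(x^{K+1})$, with $K\to\infty$ and $|c_K|\ge(CK)^{-K}$, of either of the following forms:*

*(a) $\rho=v_n$, where $n/K\to\infty$.*

*(b) $\rho=X\ell_Z+Y$, where $X,Y$ are polynomials of degree $o(K)$, of modulus at most $e^{o(K)}$ on each disc $|x|\le TK$, and $\max_{|x|\le K}|X|\ge e^{-o(K)}$.*

*Proof.* In case (a) put $X=1$, $E=ff_n$ and $U=2h$. Here $|f-f_n|\le e^{-n}$ on each disc $|x|\le TK$, for large $K$. In case (b) put $E=f$ and $U=h$. In both cases $E\rho$ is entire and $K^{-1}\log|E(Kz)|\to U$.

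By (2.1), $K^{-1}\log^+|\rho(Kz)|\to0$ in $L^1_{\rm loc}$. By Cauchy's inequality, $\max_{|x|=K}|E\rho|\ge C^{-K}$. Along a subsequence, therefore,
$$
K^{-1}\log|\rho(Kz)|\to\chi(z),\qquad\chi\le0,\qquad\chi+U\text{ subharmonic}.
$$
Schwarz's lemma gives $\chi\le\log|z|+O(1)$ near $0$. Thus $\tilde\chi=\chi-\frac12\log|z|$ tends to $-\infty$ at $0$ and at $\infty$.

Let $z_*$ be a point of least modulus at which $\tilde\chi$ is maximal. Since $\tilde\chi$ is subharmonic in the regular sectors, $z_*$ lies on a critical ray. Rotate so that $z_*>0$, and write $\chi(z_*)=-\gamma z_*$, with $\gamma\ge0$.

Apply Lemma 3.3 with $M=\gamma+1$, and choose $0<\epsilon<1/2$ with $\Gamma\cap(\gamma,\gamma+2\epsilon)=\varnothing$. Put $\beta=(\gamma+\epsilon/2)z_*$. Let $D_*$ be a small disc about $z_*$, meeting no other critical ray, on which
$$
(\gamma+\epsilon)|z|>\beta,\qquad-\beta-\tfrac12\log|z|<\tilde\chi(z_*).\tag{3.2}
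$$

**Claim.** *The function $\max(\chi,-\beta)$ is subharmonic near every real $z_1\in D_*$ with $z_1<z_*$.*

Given the claim, apply Lemma 3.2 to $\max(\chi,-\beta)-\frac12\log|z|-\tilde\chi(z_*)$ on the slit disc $D_*\setminus[z_*,\infty)$. This function vanishes there. By (3.2), $\tilde\chi$ is maximal throughout the slit disc, contrary to the choice of $z_*$.

It remains to prove the claim. Put $u=\rho/(xX)$. The hypotheses give $K^{-1}\log|X(Kz)|\to0$, so also $K^{-1}\log|u(Kz)|\to\chi$.

By Cartan's lemma, $|X|\ge e^{-o(K)}$ on $KD_*$ outside $o(K)$ discs of total radius $o(K)$. Discard the points $\mu\in\mathcal M$ within distance $1$ of these discs. By Lemma 3.3(1), there are $o(K)$ of them.

Maximality gives $\chi(z_1)<\chi(z_*)\le-\gamma z_1$. By Hartogs' lemma, there are $\sigma>0$ and a disc $D_1\subset D_*$ about $z_1$ such that
$$
|E\rho(x)|\le e^{U(x)-(\gamma+2\sigma)|x|}
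$$
for large $K$ and $x/K$ in a neighborhood of $\overline{D_1}$. Take $\eta$ small in Lemma 3.3(2). For each remaining $\mu\in KD_1$, the numbers
$$
m_l(\mu)=\frac1{2\pi i}\oint_{\partial D_\mu(\eta)}u(x)(x-\mu)^l\,dx
$$
then have modulus at most $e^{-(\gamma+\sigma)|\mu|}$.

By the residue theorem, these numbers are moments of the kind in Lemma 3.3(3). This is exact in case (b). In case (a) it holds with error $O(e^{-M|\mu|})$, by the perturbation statement. The gap in $\Gamma$ now improves the bound to
$$
|m_l(\mu)|\le e^{-(\gamma+\epsilon)|\mu|}\le e^{-\beta K}\qquad(l\ge0).
$$

Let $u_1$ be the sum of the principal parts of $u$ in these discs. At distance at least $2$ from them, $u_1=\sum_{\mu,l}m_l(\mu)(x-\mu)^{-l-1}$. Hence $\limsup K^{-1}\log|u_1(Kz)|\le-\beta$ for nonreal $z$.

The difference $u_2=u-u_1$ has $o(K)$ poles in $KD_1$. Indeed, the retained clusters account for all but $o(K)$ zeros of $f$ there. In case (a) they do the same for $f_n$, which has the same limiting Riesz measure.

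Multiply $u_2(Kz)$ by the monic polynomial in $z$ that removes its poles in $D_1$. This changes $K^{-1}\log|u_2(Kz)|$ by $o(1)$ in $L^1(D_1)$. A subsequence of these functions therefore tends to a subharmonic function $\chi_2$, or to $\chi_2=-\infty$.

We get $\max(\chi,-\beta)=\max(\chi_2,-\beta)$ almost everywhere in $D_1$. Both sides become subharmonic on adding $U$, so they agree everywhere. This proves the claim. ∎

*Proof of Theorem 3.1.* Part 1 follows from Proposition 3.5(a) and Liouville's inequality for $ff_nv_n$.

For part 2, take radii with $n_Z(R)=o(R)$. Since $n_Z(t)\le Ct$, we can choose integers $N$ with
$$
\log R+\int_0^Rn_Z(t)\,\frac{dt}t\le N=o(R).
$$
Seek $X=\sum_{j\le N}X_jx^j/j!$ and $Y=\sum_{j\le N}Y_jx^j/j!$ such that $X\cdot f\ell_Z+Yf$ vanishes to order at least $3N/2$. Both $f\ell_Z$ and $f$ are admissible. Siegel's lemma therefore gives a nonzero solution in algebraic integers of $L$ whose conjugates have modulus at most $e^{O(N)}$. Necessarily $X\ne0$, and
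$$
\max_{|x|\le N}|X|\ge e^{-O(N)},\qquad |X(x)|,|Y(x)|\le(C|x|/N)^N\quad(|x|\ge N).
$$

Suppose that $Z$ is infinite. Then $\rho=X\ell_Z+Y$ is nonzero. Let $K\ge3N/2$ be its order. Taking a norm bounds its first coefficient below by $(CK)^{-K}$.

By (2.1), the mean of $\log^+|\ell_Z|$ on $|x|=R$ is $O(\log R)$. Jensen's formula gives
$$
K\log\frac R{CK}\le N\log\frac RN+O(N).
$$
Since $R/N\to\infty$ and $K\ge3N/2$, this forces $K/N\to\infty$. But then $\rho$ contradicts Proposition 3.5(b). ∎

## 4. Irreducibility from the Szegő Curve

Pass to a subsequence along which the measures $n^{-1}\sum\delta_{\alpha/n}$, taken over the zeros of $g_n$ and over $Z$, converge vaguely to $\nu_g$ and $\nu_Z$. Theorem 1.1 will follow from the next statement.

**Theorem 4.1.** *After possibly exchanging $g_n$ and $\tilde g_n$ and passing to a further subsequence, $\nu_g=\nu_Z$.*

### 4.1. The Curve

The following description extends those of Szegő [21] for $e^x$ and of Bleher and Mallison [3] for exponential sums.

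Since $\mathcal L$ is Fuchsian with rational exponents, singularity analysis [8, Ch. VI] gives
$$
b_n=\Lambda^nn^a(\log n)^b\Big(\sum_ic_i\zeta_i^n+o(1)\Big).
$$
The sum is finite and nonempty, the $c_i$ are nonzero, and the $\zeta_i$ are distinct numbers of modulus one. We may assume that $c_i\zeta_i^n\to c_i'$ along our sequence. Put
$$
\kappa_n=\frac{(\Lambda n)^n}{n!}n^a(\log n)^b,\qquad T(z)=\sum_i\frac{c_i'\zeta_i\Lambda z}{1-\zeta_i\Lambda z}\not\equiv0.
$$
Summing upward and downward from the index $n$, dominated convergence gives, locally uniformly,
$$
\begin{aligned}
f(nz)-f_n(nz)&=\kappa_nz^n\,(T(z)+o(1))&&(|z|<1/\Lambda),\\
f_n(nz)&=\kappa_nz^n\,(-T(z)+o(1))&&(|z|>1/\Lambda).
\end{aligned}\tag{4.1}
$$

Let $V(z)=1+\log|\Lambda z|$. On each ray, $V-h$ has positive radial derivative for $|z|<1/\Lambda$, starts at $-\infty$, and is nonnegative at $|z|=1/\Lambda$. Its zeros in $|z|\le1/\Lambda$ therefore form a star-shaped closed curve $\Sigma$.

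By (4.1), $n^{-1}\log|f_n(nz)|$ tends in $L^1_{\rm loc}$ to the Lipschitz function $U_0$ that equals $h$ inside $\Sigma$ and $V$ outside. Its Riesz measure has mass one. Hence all but $o(n)$ roots of $f_n$ have modulus at most $2n/\Lambda$.

The curve divides each regular sector $S$ into a connected inner part $S^-$ and a connected outer part $S^+$. For $0\le\theta\le1$ put
$$
v_n^\theta=v_n-\theta(\ell_{f_n}-\ell_f).
$$
The function $ff_nv_n^\theta$ is entire. As in Section 3, a subsequence of $n^{-1}\log|v_n^\theta(nz)|$ tends to a function $\chi_\theta\le0$ such that $\chi_\theta+h+U_0$ is subharmonic or identically $-\infty$. In particular, $\chi_\theta$ is subharmonic on each $S^\pm$.

Theorem 3.1(1) gives $\chi_0\le\varepsilon\log|z|+O(1)$ near $0$. By the maximum principle,
$$
\chi_0<0\quad\text{on every }S^-.\tag{4.2}
$$

### 4.2. The Roots of $g_n$ Form a Periodic Pattern

**Lemma 4.2.** *Along a subsequence, each regular sector $S$ has a number $\theta_S\in[0,1]$ such that $\chi_{\theta_S}<0$ on $S^+$.*

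The main input is Helson's form [9, §6.4] of a theorem of Szegő [20]; see also [4].

**Theorem 4.3 (Szegő–Helson).** *If $(w_k)_{k\in\mathbb Z}$ takes finitely many values, and the distribution $\sum w_ke^{-2\pi ik\tau}$ vanishes on a nonempty open interval, then $(w_k)$ is periodic.*

*Proof of Lemma 4.2.* Call $z_1\in\Sigma\cap S$ *ordinary* if $|z_1|<1/\Lambda$ and $T(z_1)\ne0$. This excludes finitely many points. Near an ordinary point, (4.1) gives
$$
f_n(nz)=f(nz)\,(1-e^{\xi}),\qquad\xi=n\varphi_n(z).\tag{4.3}
$$
For a suitable branch, $\varphi_n$ converges to a holomorphic function $\varphi$ with $\operatorname{Re}\varphi=V-h$, $\varphi(z_1)=0$ and $\varphi'(z_1)\ne0$. So $\xi$ is a coordinate on a square $|\operatorname{Re}\xi|,|\operatorname{Im}\xi|\le3\delta n$.

In this square the roots of $f_n$ are the points $\xi=2\pi ik$. Put $w_k=1$ if the root belongs to $g_n$, and $w_k=0$ otherwise. Define $\omega_n$ by
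$$
\omega_n(\xi)\,d\xi=v_n(x)\,dx/x .
$$
Its only poles are simple, with residue $w_k$ at $2\pi ik$. By (2.1), $|\omega_n|\le n^{O(1)}$ at distance at least $1$ from these points. By (4.2) and Hartogs' lemma, $\omega_n$ is exponentially small on the left side of the square.

Apply the two-constants theorem to the part of the square with $\operatorname{Re}\xi\le-1$. For some $0<c<1$, it gives
$$
|\omega_n(\xi)|\le n^{O(1)}e^{c\operatorname{Re}\xi}\qquad(-3\delta n\le\operatorname{Re}\xi\le-1,\ |\operatorname{Im}\xi|\le2\delta n).
$$

Take $\phi\in C_c^\infty(0,c)$ and put $\Phi(\xi)=\int\phi(\tau)e^{-\tau\xi}\,d\tau$. For every $J$,
$$
|\Phi(\xi)|\ll_J(1+|\xi|)^{-J}\max(1,e^{-c\operatorname{Re}\xi}).
$$
Let $|2\pi k_n|\le\delta n$. Integrate $\omega_n(\xi)\Phi(\xi-2\pi ik_n)$ around a square centered at $2\pi ik_n$, whose half-side is an odd multiple of $\pi$ close to $\delta n/2$. The integral tends to zero. Thus every pointwise limit $(w_k^*)$ of the shifted sequences $(w_{k_n+k})$ satisfies
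$$
\sum_k w_k^*\,\Phi(2\pi ik)=0 .
$$

By Theorem 4.3, $(w_k^*)$ is periodic. Its Fourier coefficients at reduced fractions with a given denominator $q$ are Galois conjugate, and the one at $1/q$ vanishes if $q>1/c$. So its period divides $N=\lfloor1/c\rfloor!$. Since the $k_n$ were arbitrary, $w_{k+N}=w_k$ for all $|2\pi k|\le\delta n$ once $n$ is large.

Pass to a subsequence on which this pattern is fixed, and let $\theta_S$ be its mean. The function
$$
\omega^*(\xi)=\frac1N\sum_{k=1}^N\frac{w_k}{1-e^{(2\pi ik-\xi)/N}}
$$
tends exponentially to $0$ on the left and to $\theta_S$ on the right. The difference $\omega_n-\omega^*$ is holomorphic and polynomially bounded on $|\xi|\le\delta n/2$. It is exponentially small on a disc of radius $\asymp n$ in the left half. By the two-constants theorem, it is exponentially small on $|\xi|\le\delta n/4$.

Finally, (4.3) gives $(\ell_{f_n}-\ell_f)\,dx/x=d\xi/(1-e^{-\xi})$. Hence $\chi_{\theta_S}<0$ on an open subset of $S^+$, and therefore on all of $S^+$. ∎

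### 4.3. The Corner

Choose $z_0$ with $|z_0|=1/\Lambda$ and $h(z_0)=1$. If an exponent $\lambda$ attains the maximum defining $h(z_0)$, then $\operatorname{Re}\lambda z$ has a local maximum on $|z|=1/\Lambda$ at $z_0$. This forces $\lambda=1/z_0$. So $z_0$ lies in a regular sector $S_0$.

**Lemma 4.4.** *We have $\theta_{S_0}\in\{0,1\}$.*

*Proof.* Write $z=z_0(1+y)$. Then
$$
V-h=\operatorname{Re}\big(\log(1+y)-y\big)=-\tfrac12\operatorname{Re}y^2+O(|y|^3).
$$
A point lies outside $\Sigma$ if $|z|>1/\Lambda$ or if $V>h$. Hence $S_0^+$ contains a small sector $|\arg y|<2\pi/3$, whose opening exceeds $\pi$.

Suppose that $\theta=\theta_{S_0}$ lies in $(0,1)$. Let $z_1\in\Sigma\cap S_0$ be ordinary, and choose roots $\alpha$ of $f_n$ with $\alpha/n\to z_1$. For some $w\in\{0,1\}$, formula (4.3) gives
$$
|(ff_nv_n^\theta)(\alpha)|=|w-\theta|\,|\alpha f(\alpha)f_n'(\alpha)|=e^{2nh(z_1)+o(n)}.
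$$
Hartogs' lemma yields $\chi_\theta(z_1)=0$. Ordinary points accumulate at $z_0$, so $\chi_\theta(z_0)=0$ by upper semicontinuity. Lemma 3.2 now contradicts Lemma 4.2. ∎

*Proof of Theorem 4.1.* By (2.4), exchanging the factors replaces each $\theta_S$ by $1-\theta_S$. So we may assume that $\theta_{S_0}=0$.

Put $\Psi_n(z)=v_n(nz)/(nz)$. By (4.1), (4.2) and Lemma 4.2, it converges locally in measure to
$$
\Psi=0\ \text{ on }S^-,\qquad\Psi=\theta_S\,(1/z-\lambda_S)\ \text{ on }S^+.
$$
Up to an additive constant, $\Psi_n$ is a signed sum of the terms $(nz-\alpha)^{-1}+\mathbf 1_{|\alpha|>n}\,\alpha^{-1}$. The zero-counting bound makes this sum bounded in $L^{3/2}_{\rm loc}$. The constants are bounded because $\Psi_n\to0$ inside $\Sigma$. So $\Psi_n\to\Psi$ in $L^1_{\rm loc}$, and
$$
\bar\partial\Psi=\pi(\nu_g-\nu_Z).
$$

This measure is real, so $\operatorname{Re}(z\Psi)$ has no jump across a critical ray. On $S^+$ that function equals $\theta_S(1-h(z))$. Adjacent sectors therefore have the same $\theta_S$. Thus every $\theta_S$ is zero, $\Psi=0$, and $\nu_g=\nu_Z$. ∎

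*Proof of Theorem 1.1.* We claim that, for large $n$, in every factorization of $f_n$ into two factors over a field of degree at most $D$, one factor divides $Q_f$. If not, apply Subsection 2.2 to a sequence of counterexamples.

By Theorem 4.1, $\nu_Z=\nu_g$ has mass at most one. Thus $n_Z(tn)\le(1+o(1))n$ for every fixed $t$, and Theorem 3.1(2) shows that $Z$ is finite. Then $\nu_g=0$, so $\deg g_n=o(n)$. Now $v_n$ is a rational function of degree $o(n)$ which vanishes to order at least $\varepsilon n$. Hence $v_n=0$ and $g_n\mid Q_f$, a contradiction.

If all irreducible factors of $f_n$ over $\mathbb Q$ had degree at most $\deg Q_f$, we could group them into two factors of larger degree. So some irreducible factor $P_n$ has degree greater than $\deg Q_f$, and its cofactor divides $Q_f$.

Over a field of degree at most $D$, every irreducible factor of $P_n$ has degree at least $\deg P_n/D$. By the claim, there is only one. ∎

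## 5. From Irreducibility to the Alternating Group

To prove Theorem 1.2, we produce many long cycles in $G_n$ whose lengths are essentially shifted primes. We then show that these lengths cannot all occur in a group of any other shape.

### 5.1. Long Cycles in $G_n$

**Lemma 5.1.** *For large $n$ there are $\gg n/\log n$ primes $p\asymp n$ for which some element of $G_n$ has a cycle of length $(up+v)/w$. Here $u,w\ge1$ and $v$ are integers bounded in terms of $f$.*

*Proof.* We may assume that $a_n\ne0$. Its denominator is at least $n!/C^{n+1}$, and divides $n!$ times an integer at most $C^{n+1}$. The primes up to $\delta n$ contribute at most $n\log(\delta n)+O(n)$ to its logarithm. For small fixed $\delta$, the remaining primes therefore contribute at least $n$. By Lemma 2.3 they are at most $Cn$ and have bounded exponents. So there are $\gg n/\log n$ of them.

For such a prime, the first edge of the Newton polygon of $f_n$ ends at a point $(j,-k)$ with $1\le k\le Cj/p$. Thus $j\asymp n$ and $k=O(1)$. All earlier coefficients have valuation greater than $-k$, so (2.2) gives
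$$
p\mid q_0(j)\,j(j-1)\cdots(j-s+1).
$$
Hence $j$ has the stated form. A root of valuation $k/j$ belongs to $P_n$, since the roots of $Q_f$ are units at all large primes.

If $p$ divides $|G_n|$, an element of order $p$ has a cycle of length $p$. Otherwise the inertia group at $p$ is cyclic. Its orbit through this root has length at most $n$ and divisible by $j/\gcd(j,k)$. That length is $j$ times a rational number of bounded height, as required. ∎

### 5.2. Divisors of Shifted Primes

The next lemma is Erdős's multiplication table argument [6], applied to shifted primes.

**Lemma 5.2.** *Fix $u\ge1$ and $v$. Each of the following holds for only $o(n/\log n)$ primes $p\asymp n$:*

1. *$up+v$ has a divisor $\asymp y$, where $y\to\infty$ and $n/y\to\infty$.*
2. *All prime factors of $up+v$ lie in a given set of $n^{o(1)}$ primes.*

*Proof.* Both statements are clear if $v=0$. Otherwise we use Pollack's theorem [13, Theorem 1.1] in the following form. Let $F$ be multiplicative, with values in $[0,2]$ on prime powers. For each prime $q$ remove $\nu(q)\le1$ nonzero residue classes. Then the sum of $F$ over the remaining integers up to $x$ is
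$$
\ll\frac x{\log x}\exp\sum_{q\le x}\frac{F(q)-\nu(q)}q.
$$
Let $m\le n^{2/3}$, and remove the classes $mk\equiv v\pmod q$ for $q\le n^{1/4}$ with $q\nmid muv$. This gives
$$
\sum_{p\asymp n,\ m\mid up+v}F\Big(\frac{up+v}m\Big)\ll\frac n{\varphi(m)\log n}\exp\sum_{q\le n}\frac{F(q)-1}q.\tag{5.1}
$$
Taking $m=1$ and an indicator function for $F$ proves part 2.

For part 1 we may assume that $y\ll\sqrt n$, by passing to the complementary divisor, and that the divisor lies in $[cy,y]$. Let $\omega_y$ count distinct prime factors up to $y$. Apply (5.1) with $m=1$ and $F=1.1^{\omega_y}$. Since $1.1\log1.1>0.1$, all but $o(n/\log n)$ primes satisfy $\omega_y(up+v)\le1.1\log\log y$.

For each possible divisor $m$, apply (5.1) with $F(k)=2^{\omega_y(m)-\omega_y(mk)}$. The number of remaining primes in part 1 is
$$
\ll(\log y)^{1.1\log2-1/2}\frac n{\log n}\sum_{cy\le m\le y}\frac{2^{-\omega_y(m)}m}{\varphi(m)^2}\ll(\log y)^{1.1\log2-1}\frac n{\log n}.
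$$
The last exponent is negative. ∎

### 5.3. Blocks and the Primitive Quotient

Maróti [12, Theorem 1.1] proved that a primitive group of degree $m>24$ is of one of the following two kinds:

- It has order less than $m^{1+\log_2m}$.
- It lies between $A_t^r$ and $S_t\wr S_r$, acting on $r$-tuples of $k$-subsets of a $t$-set, where $k\le t/2$ and $m=\binom tk^r$.

*Proof of Theorem 1.2.* Choose a block system whose blocks have maximal size $B<\deg P_n$, allowing $B=1$. The group $\bar G_n$ induced on the $m$ blocks is primitive. The stabilizer of a block fixes a field of degree $m$ over which $P_n$ is reducible. By Theorem 1.1, $m\to\infty$.

Along a subsequence of any given sequence of degrees, we may fix $u,v,w$ in Lemma 5.1. Each cycle found there meets $l_2\le m$ blocks, in $l_1\le B$ points each. Since $l_1l_2\asymp n$, we have $l_1\asymp B$ and $l_2\asymp m$. As $l_1\mid up+v$, Lemma 5.2(1) rules out $B\to\infty$. Thus $B$ is bounded, and so is the integer $(up+v)/l_2$.

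Suppose that $\bar G_n$ is of the first kind, or of the second kind with $kr\to\infty$. Then its order has $n^{o(1)}$ distinct prime factors. Since $l_2$ divides this order, Lemma 5.2(2) gives a contradiction.

Suppose next that $k$ and $r$ are fixed, with $kr\ge2$. Then $t\asymp n^{1/kr}$. The $r!$-th power of our element lies in $S_t^r$, and has a cycle of length $l_3\asymp n$ with $l_3\mid l_2$. This length divides a product of $kr$ cycle lengths in $S_t$. It is therefore itself a product of $kr$ integers at most $t$, each of which must be $\asymp t$. This contradicts Lemma 5.2(1).

Hence $k=r=1$ for all large $n$, which means that $A_m\le\bar G_n$. ∎

*Proof of Corollary 1.3.* In part 1 we have $Q_f=1$. When $a_n\ne0$, the block size divides both $n$ and $B_f!$, so it equals one for $n$ coprime to $B_f!$.

For part 2, the series $f(x)={}_pF_q(x^{q-p+1})$ is an $E$-function [18, Ch. 5]. At a fixed nonzero point, the tail $f-f_n$ is asymptotic to its first nonzero term. So for large $n$ no root of $Q_f$ is a root of $f_n$, and $f_n$ is irreducible. A factorization of a long truncation of ${}_pF_q$ would give a factorization of $f_n$ by substitution. ∎
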